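# The cancellation theorem over an arbitrary base

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Tate twist is fully faithful on effective cdh motives over every noetherian base of finite dimension, after inverting the residue characteristics. For Nisnevich motives the same statement is false over $\mathbb A^3_k$, even rationally. The proof reduces to quasi-finite schemes, which are treated with Miyazaki's off-diagonal decomposition.

## 1. Introduction

Let $S$ be a noetherian scheme of finite dimension, $\mathrm{Sch}_S$ the category of separated $S$-schemes of finite type, and $\Lambda\subset\mathbb Q$ a subring. Following [CD15, CD19], let $\underline{DM}^{\rm eff}_{\rm cdh}(S,\Lambda)$ be the $\mathbb A^1$-localized derived category of cdh sheaves with transfers on $\mathrm{Sch}_S$. Let $DM^{\rm eff}(S,\Lambda)$ be its analogue for Nisnevich sheaves on smooth $S$-schemes. Inverting the Tate twist gives $\underline{DM}_{\rm cdh}(S,\Lambda)$ and $DM(S,\Lambda)$.

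The *cancellation problem* asks whether effective motives embed fully faithfully in stable ones. It is recorded as open over a general base in [Ka, §6]; see also [Sc, Remark 7.2].

**Previous results.**

- Voevodsky [V1] proved cancellation over perfect fields. After inverting the characteristic, Suslin [Su] treated imperfect fields and Kelly [Ke] treated singular varieties and the cdh topology.
- Over fields, other kinds of transfers are treated in [AGP, EHKSY, Ba, Ga].
- Voevodsky also proved a statement about presheaves over any noetherian base. Passing to motives uses strict homotopy invariance, which fails over every base of positive dimension. This failure was shown by Druzhinin, Kolderup and Østvær [DKØ], who give a substitute for framed motives over one-dimensional bases.
- Scholze [Sc] proved cancellation over any base for étale Berkovich motives. There the statement reduces to geometric points, a reduction that is not available for the categories above.
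- The stable categories over a base were identified with module categories by Cisinski–Déglise [CD15] and recently Zhang [Zh], with residue characteristics inverted. These identifications do not concern the effective categories.

**New results.**

**Theorem A.** *Suppose that every positive residue characteristic of $S$ is invertible in $\Lambda$. Then the Tate twist is fully faithful on $\underline{DM}^{\rm eff}_{\rm cdh}(S,\Lambda)$, and*
$$\Sigma^\infty:\underline{DM}^{\rm eff}_{\rm cdh}(S,\Lambda)\longrightarrow\underline{DM}_{\rm cdh}(S,\Lambda)$$
*is fully faithful. In particular, for all $X,Y\in \mathrm{Sch}_S$,*
$$\operatorname{Hom}_{\underline{DM}_{\rm cdh}(S,\Lambda)}(M(X),M(Y)[n])=H^n\,\mathrm{Tot}^{\oplus}R\Gamma_{\rm cdh}(X\times\Delta^\bullet,\Lambda_{\rm tr}(Y)).$$

This covers all $S$ with $\Lambda=\mathbb Q$, all $\mathbb Q$-schemes with $\Lambda=\mathbb Z$, and all $\mathbb Z_{(p)}$-schemes with $\Lambda=\mathbb Z[1/p]$. No regularity or excellence is assumed. We make no claim when a residue characteristic is not inverted.

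**Theorem B.** *For every field $k$ and every $\Lambda\subset\mathbb Q$, the functor $DM^{\rm eff}(\mathbb A^3_k,\Lambda)\to DM(\mathbb A^3_k,\Lambda)$ is not full, even on geometric motives.*

**Method.** Miyazaki [Mi, §3] observed that, once modifications along a boundary are inverted, a morphism $N\to S$ that is étale away from the boundary satisfies
$$N\times_SN\cong N\sqcup \mathrm{OD}.$$
He used this to construct a topology on proper modulus pairs. We use it to show that a ramified cover has a dualizable motive modulo the boundary (§4). This reduces cancellation for quasi-finite schemes to a computation in weight one (§3). A moving lemma for families of curves (§5) and a Gysin map (§6) reduce the general case to the quasi-finite one. Strict homotopy invariance and the theorem over fields are not used.

## 2. Preliminaries

In §§2–6 we assume the hypothesis of Theorem A.

### Sheaves

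Let $\mathcal D(S)$ be the derived $\infty$-category of cdh sheaves of $\Lambda$-modules with transfers on $\mathrm{Sch}_S$. Let $L(Y)=L_S(Y)$ be the sheaf associated with the presheaf of finite correspondences
$$\Lambda_{\rm tr}(Y):X\mapsto c_{\rm equi}(X\times_SY/X,0)\otimes\Lambda$$
of [SV]. By [CD19, §10.4], $\mathcal D(S)$ is symmetric monoidal with unit $\mathbf 1=L(S)$, and
$$L(X)\otimes L(Y)=L(X\times_SY),\qquad \operatorname{Hom}(L(X),F[n])=H^n_{\rm cdh}(X,F).$$

Cohomology is cdh cohomology unless stated otherwise. We view a complex of sheaves $F$ as the presheaf of complexes $R\Gamma(-,F)$. By [V2], these are exactly the presheaves that vanish on $\emptyset$ and satisfy Mayer–Vietoris for *distinguished squares*, meaning Nisnevich squares and abstract blow-up squares. So colimits of sheaves are computed sectionwise, and the $L(Y)$ are compact generators of $\mathcal D(S)$.

For a presheaf of complexes $F$ put
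$$F^P=F(-\times_SP),\qquad \operatorname{Sing}F=|F^{\Delta^\bullet}|,\qquad \Omega F=\operatorname{fib}(F^{\mathbb P^1}\xrightarrow{\infty^*}F).$$
These operations preserve sheaves. They commute with each other, with colimits, with restriction to $\mathrm{Sch}_X$, and with forgetting transfers. On $\mathcal D(S)$, Sing is the $\mathbb A^1$-localization, and $\Omega$ is right adjoint to $-\otimes T$, where $T=L(\mathbb P^1)/L(\infty)$.

Call $F$ *contractible* if $\operatorname{Sing}F=0$. Contractible presheaves form the localizing subcategory generated by the cones of $\Lambda(X\times\mathbb A^1)\to\Lambda(X)$. It is a tensor ideal, stable under sheafification. A *motivic equivalence* is a map whose cone has contractible sheafification. We will use the following criterion.

> **(C)** A presheaf of abelian groups $A$ is contractible if its identity is $\mathbb A^1$-homotopic to $0$ as a map of presheaves of sets.

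Indeed, each simplicial group $A(X\times\Delta^\bullet)$ is then contractible as a simplicial set.

Call $A\in\mathcal D(S)$ *cancellable* if the unit
$$\eta_A:A\to\Omega(A\otimes T)$$
is a motivic equivalence. Cancellable objects form a localizing subcategory. The condition says that the sheaf $\operatorname{Sing}\operatorname{cone}(\eta_A)$ vanishes, so it is local on $S$ and can be checked after forgetting transfers. We must prove that every object is cancellable.

### Stalks

A *test ring* is a henselian valuation ring $V$ of finite rank over $S$. A *stage* of $V$ is an $S$-morphism $\operatorname{Spec}V\to X$ with $X\in\mathrm{Sch}_S$. The stalk $F(V)$ is the colimit of $F(X)$ over all stages.

Henselian valuation rings form a conservative family of points of the cdh site [GK], and each is a filtered colimit of test rings. Hence stalks at test rings detect isomorphisms of sheaves. Quotients and localizations at primes of a henselian valuation ring are again henselian valuation rings. So is its integral closure in an algebraic field extension, which has the same spectrum.

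We extend cohomology by continuity to quasi-compact separated $S$-schemes; see [EHIK] for the cdh topology in this generality. By the usual limit arguments, it is nil-invariant and satisfies Mayer–Vietoris for distinguished squares with quasi-compact open part.

**Lemma 2.1.** *Let $R$ be a henselian valuation ring over $S$ with fraction field $K$. Then $L(Y)(R)$ is the free $\Lambda$-module on the closed points of $Y_K$ whose closure in $Y_R$ is finite over $R$.*

*Proof.* Use the stages $\operatorname{Spec}A$ with $A\subset R$. The transition maps are dominant, so pullback of relative cycles is extension of scalars on generic fibres. Thus the stalk embeds in the stated module. Conversely, the closure of such a point is finite and free over $R$. It descends to a finite flat closed subscheme over a stage, which defines a finite correspondence. ∎

## 3. Locally closed subschemes of the base

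**Proposition 3.1.** *For $f,g\in\mathcal O(S)$, the object $L(\{f=0,\ g\ne0\})$ is cancellable.*

Put
$$E_{f,g}=\operatorname{cone}\big(L(\{f=0\})\to\mathbf 1\big)\otimes\operatorname{cone}\big(L(\{g\neq0\})\to\mathbf 1\big).$$
The object in the proposition is built by cones and shifts from $E_{1,0},E_{f,0},E_{1,g},E_{f,g}$. So it suffices to treat $E=E_{f,g}$.

Let $\chi$ be the quotient of the constant sheaf $\mathbb Z$ by the free sheaves on $\{f=0\}$ and $\{g\ne0\}$. Its stalk at $R$ is $\mathbb Z$ if
$$f\neq0\text{ in }R\quad\text{and}\quad g\in\mathfrak m_R, \tag{1}$$
and is zero otherwise. By Lemma 2.1, the underlying complex of $E\otimes L(Y)$ is $\chi\otimes_{\mathbb Z}L(Y)$.

Let $J$ be the sheaf associated with $X\mapsto\mathcal O(X_{f\ne0})^\times$. Let $I$ be the sheaf associated with the presheaf of Zariski germs along $X_{g=0}$ of units that equal $1$ on $(X_{g=0})_{\rm red}$. Define
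$$F=\Lambda\otimes\operatorname{coker}(\chi\otimes I\to\chi\otimes J).$$
Thus
$$F(R)=\Lambda\otimes\big(R[1/f]^\times/(1+\sqrt{gR})\big)$$
if (1) holds, and $F(R)=0$ otherwise. This is a relative of the sheaf $\overline{\mathbb G}_m$ of [Sc].

**Lemma 3.2.** *There is a motivic equivalence $\chi\otimes T\to F[1]$ taking the tautological section over $\mathbb P^1$ to $\pm[\mathcal O(1)]$.*

*Proof.* We first follow [MVW, Theorem 4.1]. Let $\mathcal P(X)$ be the multiplicative monoid of monic polynomials over $\mathcal O(X)$ with invertible constant term. By Lemma 2.1 and normality of valuation rings, $\mathcal P^{\rm gp}\otimes\Lambda\to L(\mathbb G_m)$ is bijective on stalks.

The degree and the product of the roots give a surjection $\mathcal P^{\rm gp}\to\mathbb Z\oplus\mathbb G_m$. Its kernel is contractible by (C), using $p/q\mapsto(\lambda p+(1-\lambda)q)/q$. The standard cover of $\mathbb P^1$ therefore gives a motivic equivalence $T\to\mathbb G_m\otimes\Lambda[1]$ classifying $\mathcal O(\pm1)$. Tensor it with $\chi$.

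The map $\chi\otimes\mathbb G_m\otimes\Lambda\to F$ has kernel $\chi\otimes I\otimes\Lambda$ and cokernel $\chi\otimes\Gamma\otimes\Lambda$, where $\Gamma=\operatorname{coker}(\mathbb G_m\to J)$. The homotopy $1+\lambda(a-1)$ contracts $I$.

The stalk $\Gamma(R)$ is a convex subgroup of the value group of $R$. Consider
$$(\gamma,\lambda)\longmapsto\max\big(-v(\lambda),\min(\gamma,v(\lambda))\big).$$
This defines a map of sheaves of sets $\Gamma\times\mathbb A^1\to\Gamma$. Indeed, cdh-locally $\gamma=\pm[a]$, where $a$ divides a power of $f$ and either $a\mid\lambda$ or $\lambda\mid a$. The value is then $\pm[a]$ or $\pm[\lambda]$ respectively, and these local sections glue because they agree on stalks. The map is the identity at $\lambda=0$ and zero at $\lambda=1$. So $\Gamma$ is contractible by (C). ∎

Write $\widetilde H^n(\mathbb P^1_V,-)$ for the kernel of restriction to $\infty$.

**Lemma 3.3.** *Let $V$ be a test ring satisfying (1). Then $\widetilde H^1(\mathbb P^1_V,F)$ is free of rank one on $[\mathcal O(1)]$, and $\widetilde H^n(\mathbb P^1_V,F)=0$ for $n\ne1$.*

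*Proof.* **Step 1: reductions.** Let $0=\mathfrak p_0\subset\dots\subset\mathfrak p_r=\mathfrak m$ be the primes of $V$. Write $V[1/f]=V_{\mathfrak p_a}$ and $\sqrt{gV}=\mathfrak p_b$. On $V$-schemes, $F$ depends only on $(a,b)$. Denote it by $F_{a,b}$. We treat all pairs $(a,b)$.

If $a>b$, the sequence
$$0\to F_{a,b}\to F_{b,b}\oplus F_{a,b+1}\to F_{b,b+1}\to0$$
is exact. To check this at $R$, let $[\mathfrak p_\alpha,\mathfrak p_\beta]$ be the image of $\operatorname{Spec}R$ in $\operatorname{Spec}V$.

- If $\beta\le b$, then $F_{a,b}(R)=F_{b,b}(R)$ and the other terms vanish.
- If $\alpha>b$, then $F_{a,b}(R)=F_{a,b+1}(R)$ and the other terms vanish.
- Otherwise $F_{a,b}(R)\to F_{a,b+1}(R)$ and $F_{b,b}(R)\to F_{b,b+1}(R)$ are surjective with the same kernel.

All four maps preserve $[\mathcal O(1)]$. By induction on $a-b$ we may therefore assume $a\le b$.

Put $V_1=V_{\mathfrak p_b}/\mathfrak p_a$. For each henselian valuation ring $R$ over $V$, the ring $R_1=(R\otimes_VV_1)_{\rm red}$ is zero or a henselian valuation ring. The formula for the stalks gives $F(R)=F(R_1)$; here one uses that $\mathfrak q=\mathfrak qR_{\mathfrak q}$ for every prime $\mathfrak q$ of $R$. Thus $F$ is the derived direct image of its restriction to $V_1$.

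We may now assume $(a,b)=(0,r)$. With $K=\operatorname{Frac}V$, we have
$$F(R)=\Lambda\otimes\big((R\otimes_VK)^\times/(1+\sqrt{\mathfrak mR})\big)$$
if $V\to R$ is injective and local, and $F(R)=0$ otherwise.

**Step 2: vanishing for $n\geq2$.** The cohomology of $F$ vanishes on schemes with empty generic fibre. It is therefore invariant under proper maps that are isomorphisms on generic fibres. Hence
$$H^n(\mathbb P^1_V,F)=\varinjlim_XH^n(X,F)=\varinjlim_XH^n_{\rm Nis}(X,F), \tag{2}$$
where $X$ runs over the integral schemes proper and birational over $\mathbb P^1_V$.

For the second equality, consider the limit of the small Nisnevich sites of the $X$. It has enough points, given by henselizations of étale algebras over valuation rings of $K(t)$. These are henselian valuation rings, so they have no higher cdh cohomology.

On each $X$, the sheaf $F$ is supported on the closed fibre, which is a curve. So (2) vanishes for $n\ge2$.

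**Step 3: $K$ algebraically closed.** For a finite set $D\subset\mathbb P^1(K)$ containing $0,1,\infty$, let $X_D$ be the stable $D$-marked model over $V$ [Kn]. Its closed fibre $C_D$ is a tree of projective lines. Zariski-locally, $X_D$ is $\operatorname{Spec}V[x]$ or $\operatorname{Spec}V[x,y]/(xy-\pi)$, with $x$ fractional linear in $t$.

At a smooth point of $C_D$, a linear factor $x-c$ whose zero does not specialize to that point is a constant times a unit. At a node, it is a constant times a unit if $v(c)\le0$, and $x$ times a unit if $v(c)\ge v(\pi)$. In the remaining case its zero specializes to the node.

Consequently, any $h\in K(t)^\times$ with divisor supported in $D$ is locally a unit times $cx^m$. Here $m\neq0$ is needed only at nodes and marked points. At each of these choose $\xi$ with $c\xi^m=1$, and add the points $x=0,\xi,\infty$ to $D$. On the new model $x/\xi$ extends to a morphism to $\mathbb P^1$, and hence so does $h$. It follows that the $X_D$ are cofinal in (2).

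Let $\Gamma_D$ be the Zariski sheaf of Cartier divisors on $X_D$ that are trivial on the generic fibre, pulled back to $(C_D)_{\rm Nis}$. The description of linear factors gives an exact sequence
$$0\to K^\times/V^\times\to\Gamma_D\to\bigoplus_{\text{nodes}}\mathbb Z\to0,$$
with a constant sheaf on the left and skyscrapers on the right.

On $(C_D)_{\rm Nis}$, take the sheaf generated by the units of $\mathcal O_{X_D}$ and the local equations of these divisors. Let $F_D$ be its quotient by $1+\mathfrak m\mathcal O_{X_D}$. Then
$$0\to\mathcal O_{C_D}^\times\to F_D\to\Gamma_D\to0$$
is exact. On the limit site, $\varinjlim F_D\otimes\Lambda\to F$ is an isomorphism. This is seen on stalks, because étale extensions and henselization preserve value groups and the $C_D$ are reduced.

Since $C_D$ is a tree, $H^1(C_D,\Gamma_D)=0$, and $H^0(C_D,\Gamma_D)$ is an extension of $\mathbb Z^{\rm nodes}$ by $K^\times/V^\times$. The generator belonging to a node is represented by the divisor with equation $x$ near the node, $1$ on one side of it, and $\pi$ on the other. Its degrees are $1$ and $-1$ on the two adjacent components, and $0$ elsewhere. So the connecting map
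$$\mathbb Z^{\rm nodes}\to\operatorname{Pic}(C_D)=\mathbb Z^{\rm components}$$
is the boundary map of the dual tree. Therefore $H^0(C_D,F_D)=K^\times/(1+\mathfrak m)$, and total degree identifies $H^1(C_D,F_D)$ with $\mathbb Z$. Passing to the limit proves the lemma in this case.

**Step 4: descent.** If $\operatorname{char}K=p>0$, then $F(R)=F(R_{\rm perf})$, since $p\in\Lambda^\times$. So cohomology of $F$ is invariant under perfection, and we may assume $K$ perfect.

Let $K'/K$ be finite Galois with group $G$ and valuation ring $V'$. Put $F'(U)=R\Gamma(U_{V'},F)$. We claim that the cone of $F\to(F')^{hG}$ lies in cohomological degrees $\ge2$.

It suffices to check this at $R$ with $V\to R$ injective and local, since the other stalks vanish. The normalization $\prod R_i$ of $R\otimes_VV'$ is a product of henselian valuation rings, and has the same generic fibre over $V$. By the invariance in Step 2 and continuity, $F'(R)=\prod F(R_i)$. This $G$-module is induced from the stabilizer $H$ of one factor $R_1$.

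The group $\Lambda\otimes(1+\sqrt{\mathfrak mR_1})$ is uniquely divisible, by Hensel's lemma and the hypothesis on $\Lambda$. Hilbert 90 applies to the Galois extension of local rings $R\otimes_VK\to R_1\otimes_VK$. Hence $F(R_1)^H=F(R)$ and $H^1(H,F(R_1))=0$, proving the claim.

It follows that $\widetilde H^0(\mathbb P^1_V,F)$ injects into $\widetilde H^0(\mathbb P^1_{V'},F)$. Passing to the limit over $K'$ and using Step 3 shows that it is zero. The same holds for each $V'$. The claim now gives
$$\widetilde H^1(\mathbb P^1_V,F)=\widetilde H^1(\mathbb P^1_{V'},F)^G.$$
So this group injects into the group $\Lambda\cdot[\mathcal O(1)]$ found over $\overline K$. It contains $[\mathcal O(1)]$, which finishes the proof. ∎

*Proof of Proposition 3.1.* Consider
$$E\xrightarrow{\eta}\Omega(\chi\otimes T)\to\Omega F[1].$$
The second map is a motivic equivalence by Lemma 3.2. At a test ring satisfying (1), the composite sends $1$ to $\pm[\mathcal O(1)]$, so it is an isomorphism by Lemma 3.3. At any other test ring, its source and target vanish. Thus $\eta$ is a motivic equivalence. ∎

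## 4. The off-diagonal and quasi-finite schemes

Let $B\subset S$ be closed, and put
$$L^B(Y)=L(Y)/L(Y_B),\qquad \epsilon=L^B(S).$$
Then $L^B(Y)=L(Y)\otimes\epsilon$. Since $B\times_SB=B$, the object $\epsilon$ is an idempotent algebra. Its modules form a full subcategory of $\mathcal D(S)$, stable under $\Omega$ and under tensor product with any object.

**Lemma 4.1.** *If $Y'\to Y$ is finite, and is a universal homeomorphism over $S\setminus B$, then $L^B(Y')\to L^B(Y)$ is an isomorphism.*

*Proof.* Use Lemma 2.1. If the generic point of $R$ maps to $B$, both stalks vanish. Otherwise the map matches the two bases, up to multiplicities that are degrees of purely inseparable extensions. These are units in $\Lambda$. ∎

So $L^B$ disregards finite modifications along the boundary, as Miyazaki's modulus pairs do, and his decomposition is available.

**Lemma 4.2.** *Let $N\to S$ be finite flat, and étale over $S\setminus B$. Then $\mathsf N=L^B(N)$ is a dualizable $\epsilon$-module. If $A$ is a cancellable $\epsilon$-module, so is $\mathsf N\otimes A$.*

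*Proof.* The diagonal of $N\setminus N_B$ is open in $N\times_SN$. Let $\mathrm{OD}$ be its closed complement. Lemma 4.1, applied to $N\sqcup\mathrm{OD}\to N\times_SN$, gives
$$\mathsf N\otimes\mathsf N=\mathsf N\oplus L^B(\mathrm{OD}).$$
Let $\Delta$ and $\mu$ be the inclusion of and projection onto the first summand. Let $\pi:\mathsf N\to\epsilon$ be the structure map, and let $\tau:\epsilon\to\mathsf N$ be the finite correspondence $[N]$. Put
$$\mathrm{ev}=\pi\mu,\qquad\mathrm{coev}=\Delta\tau.$$

The map $(\mathrm{ev}\otimes1)(1\otimes\Delta):\mathsf N\otimes\mathsf N\to\mathsf N$ is the identity on the diagonal summand and zero on the other. So it equals $\mu$.

Also $\mu(1\otimes\tau)=1$. Indeed, on a nonzero stalk, $1\otimes\tau$ sends a point $x$ of the étale $K$-scheme $N_K$ to $[x\times_KN_K]$, whose diagonal part is $[x]$.

This proves one triangle identity, and the other follows by symmetry. By dualizability, the natural map
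$$\mathsf N\otimes\Omega(A\otimes T)\to\Omega(\mathsf N\otimes A\otimes T)$$
is an isomorphism. It identifies $\mathsf N\otimes\eta_A$ with $\eta_{\mathsf N\otimes A}$. ∎

**Proposition 4.3.** *If $Z\in\mathrm{Sch}_S$ is quasi-finite over $S$, then $L(Z)$ is cancellable.*

*Proof.* Fix a test ring $V$. Call a finitely presented separated $V$-scheme *good* if it has a model $Z_X$ over some stage $X$ with $L_X(Z_X)$ cancellable. We show that all quasi-finite ones are good. This implies that every stalk of $\operatorname{Sing}\operatorname{cone}(\eta_{L(Z)})$ vanishes.

Such a scheme has finitely many points, and we induct on their number. Each construction below involves finitely many finitely presented schemes. It therefore descends to a stage, together with the stated properties [EGA, §§8, 11, 17], and we work over that stage.

If $Z$ is reducible, write it as a union of two smaller finitely presented closed subschemes and apply Mayer–Vietoris.

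Let $Z$ be irreducible, with generic point $z$ over $\mathfrak p\in\operatorname{Spec}V$. By Zariski's main theorem, $Z$ is open in an irreducible finite $V$-scheme. Since $V$ is henselian, the latter maps homeomorphically onto $\operatorname{Spec}V/\mathfrak p$. After changing $Z$ by nilpotents, it is therefore finite and homeomorphic over a subscheme $Z_0=\{f=0,\ g\ne0\}$ of $\operatorname{Spec}V$.

Choose $b\in V$ with $V[1/b]=V_{\mathfrak p}$, and put $B=\{b=0\}$. Let $k_s$ be the separable closure of $k(\mathfrak p)$ in $k(z)$. Choose a primitive element of $k_s$ integral over $V/\mathfrak p$, and lift its minimal polynomial to a monic $h\in V[x]$. Then $N=\operatorname{Spec}V[x]/(h)$ is finite flat, and étale away from $B$.

The inclusion $k_s\subset k(z)$ defines a point of $Z\times_VN$. Let $Z'$ be a finitely presented closed subscheme supported on its closure. The maps
$$Z\leftarrow Z'\to N\times_VZ_0$$
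are finite, and are universal homeomorphisms away from $B$. By Lemma 4.1,
$$L^B(Z)\cong L^B(N)\otimes L^B(Z_0).$$

The schemes $Z_B$ and $(Z_0)_B$ are good by induction, and $Z_0$ is good by Proposition 3.1. Hence $L^B(Z_0)$ is cancellable. By Lemma 4.2 so is $L^B(Z)$, and therefore so is $L(Z)$. ∎

## 5. Families of curves

An *index system* is a presheaf $\mathcal I$ of directed posets on $\mathrm{Sch}_S$. A *family* over $\mathcal I$ assigns to each $i\in\mathcal I(X)$ a presheaf of complexes $E_i$ on $\mathrm{Sch}_X$, functorially in $i$ and compatibly with restriction in $X$. Define a presheaf on $\mathrm{Sch}_S$ by
$$\Big(\int_{\mathcal I}E_i\Big)(X)=\varinjlim_{i\in\mathcal I(X)}E_i(X).$$
Our families are built from the cohomology of subsheaves of fixed sheaves, so Godement resolutions make them strictly functorial.

**Lemma 5.1.** *If every $E_i$ is contractible, so is $\int_{\mathcal I}E_i$.*

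*Proof.* The presheaf is the realization of a simplicial object with terms
$$X\mapsto\bigoplus_{i_0\le\dots\le i_n\in\mathcal I(X)}E_{i_0}(X).$$
The $n$-th term is the left Kan extension of the presheaf $(X,i_\bullet)\mapsto E_{i_0}(X)$ on the category of pairs $(X,i_\bullet)$. That presheaf is killed by Sing. So it lies in the localizing subcategory generated by the cones of the projections $(X\times\mathbb A^1,i_\bullet)\to(X,i_\bullet)$. Left Kan extension takes these cones to contractible presheaves. ∎

For $W\in\mathrm{Sch}_S$, let $\mathcal I_d(W)(X)$ be the set of closed subschemes of $W_X$ whose fibres over $X$ have dimension at most $d$.

**Lemma 5.2.** *The maps*
$$\int_{Z\in\mathcal I_0(W)}L(Z)\to L(W),\qquad\int_{Z\in\mathcal I_1(W)}\Omega L(Z)\to\Omega L(W)$$
*become isomorphisms after cdh sheafification.*

*Proof.* Fix $d$ and a test ring $V$. For a separated $V$-scheme $U$ of finite type, put
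$$G^n(U)=\varinjlim_{X,Z}H^n\big(U,L_X(W_X)/L_X(Z)\big),$$
where $X$ runs over stages and $Z\in\mathcal I_d(W)(X)$. Let $\mathcal C$ be the class of those $U$ whose fibres have dimension at most $d$. We show that $G^n$ vanishes on $\mathcal C$. Taking $U=\operatorname{Spec}V$ for $d=0$ and $U=\mathbb P^1_V$ for $d=1$ then gives the lemma.

These schemes have noetherian underlying spaces. We also use [EGA, 14.3.10]:

> $(*)$ All nonempty fibres of an irreducible scheme of finite type over a valuation ring have the same dimension.

Induct on $n$, starting from $G^{-1}=0$. By Mayer–Vietoris and the induction hypothesis, a class in $G^n$ is zero if it vanishes on the cover given by a distinguished square in $\mathcal C$. The same then holds for any Nisnevich cover.

Let $x\in G^n(U)$ with $U\in\mathcal C$. By noetherian induction, we may assume that $U$ is integral and that $x$ vanishes on every smaller closed subscheme.

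On some cdh cover, $x$ is zero if $n>0$, and is represented by finite correspondences to $W$ if $n=0$. Every cdh cover is refined by a Nisnevich cover of a proper cdh cover. Let $U'$ be the closure of a lift of the generic point of $U$ to that proper cover. Then $U'\to U$ is proper and birational, and $U'\in\mathcal C$ by $(*)$. It suffices to show that $x$ vanishes on each member $U''$ of the induced Nisnevich cover of $U'$.

This is clear if $n>0$. If $n=0$, the correspondence is supported on a closed subscheme of $U''\times_SW$ that is finite over $U''$. By $(*)$, the closure of its image in $W_V$ has fibres of dimension at most $d$. Give this closure a finitely presented scheme structure. It descends to some $Z\in\mathcal I_d(W)(X)$. The correspondence is then a section of $L_X(Z)$, so $x|_{U''}=0$. ∎

Now let $S$ be affine, and let $Y\subset\mathbb A^m_S$ be closed, with coordinates $y_1,\dots,y_m$. Let $\mathbb P$ be a projective line over $S$ with coordinate $u$, and put $W=Y\times_S\mathbb P$. Let $\mathcal G\subset\mathcal I_1(W)$ be the index system of those $C\subset W_X$ for which
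$$C_0=C\cap\{u=0\}$$
is quasi-finite over $X$.

**Lemma 5.3.** *The map $\int_{C\in\mathcal G}\Omega L(C)\to\Omega L(W)$ is a motivic equivalence.*

The substitution below is Nagata's, from Noether normalization. Related uses of large powers occur in [V1, GNP].

*Proof.* For $\mathcal J\subset\mathcal I_1(W)$, let $Q(\mathcal J)$ be the cone of
$$\int_{\mathcal J\cap\mathcal G}\Omega L(C)\to\int_{\mathcal J}\Omega L(C).$$
By Lemma 5.2, it suffices to show that $Q=Q(\mathcal I_1(W))$ is contractible.

For $e\ge2$, let $\mathcal J_e$ consist of those $C$ such that every reduced irreducible component of every geometric fibre of $C\cap\{u\ne\infty\}\subset\mathbb A^{m+1}_X$ has degree less than $e$. This is an index system. By Bézout's inequality, every $C$ belongs to some $\mathcal J_e$. Hence $Q=\varinjlim_e Q(\mathcal J_e)$.

Put $a(y)=\sum_{i=1}^my_i^{e^i}$. Let $\Gamma\subset\mathbb A^{m+1}$ be an integral curve of degree less than $e$ over an algebraically closed field, and let $\lambda$ be a nonzero constant. We claim that $u+\lambda a(y)$ is nonconstant on $\Gamma$.

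This is clear if all the $y_i$ are constant. Otherwise choose a place at which some $y_i$ has a pole, and take $i$ maximal. Every coordinate has pole order less than $e$ there. So $y_i^{e^i}$ has pole order at least $e^i$, while all other terms have smaller pole order. This proves the claim.

The automorphism
$$(y,u,\lambda)\mapsto(y,u+\lambda a(y),\lambda)$$
of $W\times\mathbb A^1$ therefore takes $C\times\mathbb A^1$, for $C\in\mathcal J_e(X)$, to a family that satisfies the condition defining $\mathcal G$ over $\lambda\neq0$. If also $C\in\mathcal G(X)$, the condition holds for all $\lambda$.

We obtain a map $Q(\mathcal J_e)\to Q^{\mathbb A^1}$ that is the canonical map at $\lambda=0$ and is null at $\lambda=1$. Thus $\operatorname{Sing}Q(\mathcal J_e)\to\operatorname{Sing}Q$ is zero on cohomology. Taking the colimit over $e$ gives $\operatorname{Sing}Q=0$. ∎

## 6. Proof of Theorem A

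We need a Gysin map for the divisor $\{u=0\}$ that requires no smoothness.

**Lemma 6.1.** *Let $\Phi$ be a functor from $\mathrm{Sch}_{\mathbb P}$ to a stable $\infty$-category. Suppose that it takes abstract blow-up squares to cocartesian squares and inverts projections of line bundles. Put*
$$\Phi_T(H)=\operatorname{cone}\big(\Phi(H)\xrightarrow{\infty}\Phi(H\times\mathbb P^1)\big).$$
*Then the map $c:\Phi(\mathbb P)\to\Phi_T(\mathbb P)$ induced by the diagonal $\delta:\mathbb P\to\mathbb P\times\mathbb P^1$ lifts to a map $\gamma:\Phi(\mathbb P)\to\Phi_T(0)$.*

*Proof.* The functor $\overline\Phi(H)=\operatorname{cone}(\Phi(H_{u=0})\to\Phi(H))$ inverts line bundle projections, and proper maps that are isomorphisms over $u\ne0$. It suffices to show that $\overline\Phi(\delta)$ and $\overline\Phi(\infty)$ are homotopic. Then $c$ becomes null in $\overline\Phi_T(\mathbb P)$, which is the cone of $\Phi_T(0)\to\Phi_T(\mathbb P)$.

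Let $t$ be the coordinate on the second factor. Glue $\{u\ne0\}\times\mathbb P^1_t$ and $\{u\ne\infty\}\times\mathbb P^1_s$ by $s=t/u$, and call the result $P'$. There are proper maps
$$\mathbb P\times\mathbb P^1\leftarrow\mathrm{Bl}_{(0,0)}(\mathbb P\times\mathbb P^1)\to P'.$$
Both are isomorphisms over $u\ne0$, so $\overline\Phi$ inverts them.

The sections $\delta$ and $\infty$ lift to the blow-up. In $P'$, both avoid the section given by $t=0$ and $s=0$. The complement of that section is a line bundle over $\mathbb P$. Any two sections of a line bundle induce homotopic maps under $\overline\Phi$. ∎

*Proof of Theorem A.* Cancellability is local, so assume $S$ affine. It suffices to treat the generators $L(Y)$ with $Y\subset\mathbb A^m_S$ closed.

Let $\mathcal M$ be the $\infty$-category of presheaves of complexes on $\mathrm{Sch}_S$, localized at motivic equivalences. Define three functors $\mathrm{Sch}_{\mathbb P}\to\mathcal M$:
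$$\Phi'(H)=\int_{Z\in\mathcal I_0(Y)}\Omega L(Z\times_SH),\qquad
\Phi(H)=\int_{C\in\mathcal G}\Omega L(C\times_{\mathbb P}H),\qquad
\Phi''(H)=\Omega L(Y\times_SH).$$
They satisfy the hypotheses of Lemma 6.1, by cdh descent and Lemma 5.1. The assignment $Z\mapsto Z\times_S\mathbb P$ and the inclusions $C\subset W_X$ give natural transformations
$$\Phi'\xrightarrow{\alpha}\Phi\xrightarrow{\beta}\Phi''.$$

The map $\beta$ is an equivalence at $H=\mathbb P$, by Lemma 5.3. The map $\alpha$ is an equivalence whenever $H$ lies over $u=0$. Indeed, then $C\times_{\mathbb P}H=C_0\times_SH$, and $C\mapsto C_0$ is an order-preserving retraction of $\mathcal G(X)$ onto $\mathcal I_0(Y)(X)$.

Apply Lemma 6.1 to the single functor $(\Phi'\to\Phi\to\Phi'')$, which takes values in $\mathrm{Fun}(\Delta^2,\mathcal M)$. We obtain a commutative diagram
$$\begin{array}{ccccc}
\Phi'(\mathbb P)&\xrightarrow{\ \alpha\ }&\Phi(\mathbb P)&\xrightarrow[\sim]{\ \beta\ }&\Phi''(\mathbb P)\\
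\downarrow{\scriptstyle\gamma'}&&\downarrow{\scriptstyle\gamma}&&\downarrow{\scriptstyle\gamma''}\\
\Phi'_T(0)&\xrightarrow[\sim]{\ \alpha_T\ }&\Phi_T(0)&\xrightarrow{\ \beta_T\ }&\Phi''_T(0).
\end{array}$$

The functors $\Phi'$ and $\Phi''$, and the transformation $\beta\alpha$, depend on $H$ only as an $S$-scheme. Composing with the projection $\mathbb P\to S=0$ shows that $\gamma'$ and $\gamma''$ are the canonical quotient maps by the section $\infty$. They have canonical sections $\sigma'$ and $\sigma''$. Writing $\theta=\beta_T\alpha_T$, these satisfy $\sigma''\theta=\beta\alpha\sigma'$.

Put $\rho=\alpha_T^{-1}\gamma\beta^{-1}\sigma''$. Then
$$\theta\rho=\gamma''\sigma''=1,\qquad\rho\theta=\alpha_T^{-1}\gamma\alpha\sigma'=\gamma'\sigma'=1.$$
So $\theta$ is an equivalence. It is the bottom map in the commutative square
$$\begin{array}{ccc}
\int_{\mathcal I_0(Y)}L(Z)&\longrightarrow&L(Y)\\
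\downarrow&&\downarrow{\scriptstyle\eta}\\
\int_{\mathcal I_0(Y)}\Omega(L(Z)\otimes T)&\xrightarrow{\ \theta\ }&\Omega(L(Y)\otimes T).
\end{array}$$
The top map is an equivalence by Lemma 5.2. The left map is an equivalence by Proposition 4.3, applied over every $X\in\mathrm{Sch}_S$, and Lemma 5.1. Hence $L(Y)$ is cancellable, and the Tate twist is fully faithful.

The motive $T$ is compact, and the cyclic permutation of $T^{\otimes3}$ is the identity. So, for compact $A$, the usual formula for stabilization [CD19, §5.3] gives
$$\operatorname{Hom}(\Sigma^\infty A,\Sigma^\infty A')=\varinjlim_n\operatorname{Hom}(A\otimes T^{\otimes n},A'\otimes T^{\otimes n})=\operatorname{Hom}(A,A').$$
Compact objects generate, so $\Sigma^\infty$ is fully faithful. The formula in the theorem follows because Sing is the $\mathbb A^1$-localization. ∎

## 7. Proof of Theorem B

We use a normal surface whose resolution contains a cycle of curves. Singular surfaces play a similar role in Ayoub's counterexample to connectivity [Ay].

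Let $S=\mathbb A^3_k$, and put
$$B=\{xyz+x^4+y^4+z^4=0\},\qquad U=S\setminus B.$$
At a singular point of $B$, the equation and Euler's relation give $xyz=0=x^4+y^4+z^4$. If, say, $z=0$, the $z$-derivative gives $xy=0$, and then $x=y=0$. So the origin is the only singular point, and the hypersurface $B$ is normal.

The blow-up $\widetilde B$ of the origin has three charts of the form
$$y'z'+x(1+y'^4+z'^4)=0.$$
Thus $\widetilde B$ is smooth, and its exceptional curve $E$ is a triangle of projective lines.

**The effective group.** For smooth $X/S$, the restriction of $\Lambda_{\rm tr}(U)$ to $X_{\rm Nis}$ is the extension by zero of the constant sheaf on $X_U$. Both $X$ and $X_B$ are normal, so constant sheaves on them have no higher Nisnevich cohomology. Hence
$$R\Gamma_{\rm Nis}(X,\Lambda_{\rm tr}(U))=\operatorname{fib}\big(\Lambda^{\pi_0(X)}\to\Lambda^{\pi_0(X_B)}\big).$$
This is $\mathbb A^1$-invariant, so $\Lambda_{\rm tr}(U)$ is already $\mathbb A^1$-local. Therefore
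$$\operatorname{Hom}_{DM^{\rm eff}(S,\Lambda)}(\mathbf 1,M(U)[3])=0.$$

**The stable group.** By compactness, its rationalization is computed in $DM(S,\mathbb Q)$. Since $S$ is regular and excellent, this is the category of Beilinson motives [CD19, Theorem 16.1.4]. Beilinson motives satisfy localization and cdh descent. On a regular scheme $X$, their weight-zero cohomology $H^n(X,\mathbb Q(0))$ is $\mathbb Q^{\pi_0(X)}$ for $n=0$ and vanishes for $n>0$ [CD19, §14].

Apply in turn localization, the blow-up square of $\widetilde B\to B$, and descent for the three components of $E$. This gives
$$\operatorname{Hom}_{DM(S,\mathbb Q)}(\mathbf 1,M(U)[3])\cong H^2(B,\mathbb Q(0))\cong H^1(E,\mathbb Q(0))\cong\mathbb Q.$$
So the stable group is nonzero, while the effective group vanishes. ∎
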